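\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\SSS}{\mathbb S}
\newcommand{\K}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ot}{\otimes}
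\newcommand{\one}{\mathbf 1}
\newcommand{\Vir}{\mathrm{Vir}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Lie}{Lie}

\begin{document}

\title[Simple enveloping algebras at nonzero level]{Simple enveloping algebras at nonzero level: divergence zero vector fields on a torus and the Virasoro algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\ge2$, let $\SSS_n$ be the Lie algebra of divergence zero vector fields on an $n$-dimensional torus, and let $\omega$ be a $2$-cocycle on $\SSS_n$. We prove that the $\omega$-twisted enveloping algebra of $\SSS_n$ is simple if and only if $\omega$ is not a coboundary on $[\SSS_n,\SSS_n]$. This follows from a description of all two-sided ideals at nonzero level for a large class of Lie algebras built from local fields. The same description shows that $U(\Vir)/(C-c)$ is simple for every $c\ne0$, as conjectured by Petukhov and Sierra, and its proof settles a related conjecture of Etingof. We also obtain a necessary and sufficient condition for simplicity for Lie conformal algebras of arbitrary rank, and simplicity for Hamiltonian, quantum torus and toroidal extended affine Lie algebras.
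\end{abstract}

\maketitle

\noindent{\em Keywords:} divergence zero vector fields, Virasoro algebra, central extension, primitive ideal, simple ring, Lie conformal algebra.

\smallskip
\noindent{\em 2020 Math. Subj. Class.:} 17B35, 17B66, 17B68, 17B69, 16D30.

\section{Introduction}

We work over $\C$. Associative algebras are unital and their ideals are two-sided. We write $A_n=\C[x_1^{\pm1},\dots,x_n^{\pm1}]$, and $\K_n$ for the Weyl algebra of differential operators on $A_n$. The enveloping and symmetric algebras of a Lie algebra $\fg$ are $U(\fg)$ and $S(\fg)$.

The simple modules over a Lie algebra can rarely be listed. The usual first step is to sort them by their annihilators, that is, to find the primitive ideals of the enveloping algebra \cite{Di}. For Lie algebras of vector fields, much of the theory rests on modules with nonzero annihilator. Extending work of Talboom \cite{T}, Dubsky, Guo, Yao and Zhao \cite{DGYZ} attached a module $\mathcal F(P,V)$ over the divergence zero algebra $\SSS_n$ to a $\K_n$-module $P$ and an $\mathfrak{sl}_n$-module $V$, and decided when it is simple. All these modules come from one homomorphism
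\begin{equation}\label{shen}
U(\SSS_n)\longrightarrow \K_n\ot U(\mathfrak{sl}_n).
\end{equation}
Its kernel is nonzero, since the target has finite Gelfand--Kirillov dimension. Likewise, a key step in the classification by Billig and Futorny \cite{BF} of simple Harish-Chandra modules over the Witt algebras is to find elements of the enveloping algebra, the differentiators, which annihilate a given cuspidal module.

The Lie algebra $\SSS_n$ has nontrivial central extensions, and hence modules of nonzero level; see \cite{LS} for $n=2$. Can such a module satisfy any relation that does not already hold in the twisted enveloping algebra? For the Virasoro algebra, Petukhov and Sierra conjectured that the answer is no: the ring $U(\Vir)/(C-c)$ should be simple whenever $c\neq0$ (see \cite{FKK}). Iyudu and Sierra \cite{IS} showed that its proper quotients have finite Gelfand--Kirillov dimension and that Verma modules are faithful. Petukhov and Sierra \cite{PS} proved that $S(\Vir)/(C-c)$ is Poisson simple. Biswal and Sierra \cite{BS} proved the analogue of the conjecture for affine Kac--Moody algebras. Most recently, Feigin, Kanel-Belov and Khoroshkin \cite{FKK} reduced the Virasoro case to a non-splitting conjecture of Etingof, which they left open.

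In this paper we answer the question for every central extension of $\SSS_n$, and we prove both conjectures. The main theorem applies to a Lie algebra $\fg$ with a central element $z$ and a nondegenerate system of fields (Definition \ref{system}). It says that every ideal of $U(\fg)/(z-1)$ is generated by its intersection with the enveloping algebra of the centralizer of the fields. In our examples this centralizer is the center, so the ideals are completely determined.

Section 2 describes the central extensions of $\SSS_n$ and introduces systems of fields. Section 3 proves the main theorem (Theorem \ref{main}). Section 4 applies it to $\SSS_n$ (Theorem \ref{Sn}), and then to Hamiltonian, quantum torus and toroidal extended affine Lie algebras. Section 5 gives a necessary and sufficient condition for Lie conformal algebras (Theorem \ref{conf}) and proves the conjectures of Petukhov--Sierra (Theorem \ref{vir}) and Etingof (Proposition \ref{etingof}).

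The method is a pigeonhole argument. We act with $k$ fields on an element of degree $k$ and multiply by a polynomial that prevents two fields from acting on the same factor. This removes all terms of lower degree, after which the $k$ factors can be treated independently. Clearing commutators by such polynomials is standard for formal distributions \cite{K,GK}. Our operators are many-variable relatives of the differentiators of \cite{BF}, and powers of the Vandermonde determinant play a related role in \cite{FKK}. We use no results from \cite{BF,BS,FKK,IS,PS}.

\section{Central extensions and fields}

\subsection{The algebras $\cU(\fg)$ and $\cP(\fg)$}
Let $\fg$ be a Lie algebra with a fixed nonzero central element $z$. Put
$$\cU(\fg)=U(\fg)/(z-1),\qquad \cP(\fg)=S(\fg)/(z-1).$$
The first is an associative algebra and the second is a Poisson algebra. Both contain $\fg$, with $z=1$, and $\fg$ acts on both by derivations $\ad X$.

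Let $\fc$ be a subalgebra containing $z$, let $\fm$ be a linear complement of $\fc$, and let $\Sigma^k\subseteq\fm^{\ot k}$ be the space of symmetric tensors. By the PBW theorem, multiplication is a linear isomorphism
\begin{equation}\label{pbw}
\bigoplus_{k\ge0}\Sigma^k\ot\cU(\fc)\longrightarrow\cU(\fg),
\end{equation}
and similarly for $\cP$. The PBW theorem also shows that $\cU(\fg)$ has infinite Gelfand--Kirillov dimension if $\dim\fg=\infty$.

\begin{lemma}\label{obvious}
If $\fg$ has a nonzero ideal $\fa$ with $z\notin\fa$, then $\cU(\fg)$ is not simple and $\cP(\fg)$ is not Poisson simple.
\end{lemma}

\begin{proof}
The surjections onto the nonzero algebras $\cU(\fg/\fa)$ and $\cP(\fg/\fa)$ kill $\fa$.
\end{proof}

\subsection{The Lie algebra $\SSS_n$ and its central extensions}
Let $n\ge2$. Let $e_1,\dots,e_n$ be the standard basis of $\C^n$ and $(\,\cdot\,|\,\cdot\,)$ the standard bilinear form. The Lie algebra $\SSS_n$ is spanned by the vector fields
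$$D(u,r)=x^r\sum_{i}u_ix_i\frac{\partial}{\partial x_i},\qquad u\in\C^n,\ r\in\Z^n,\ (u|r)=0,$$
with bracket $[D(u,r),D(v,s)]=D\big((u|s)v-(v|r)u,\ r+s\big)$. It is $\Z^n$-graded, and $\SSS_n=\fh\oplus\SSS_n'$, where $\fh$ is the component of degree $0$ and $\SSS_n'=[\SSS_n,\SSS_n]$ is the sum of the other components.

The elements $d_{ab}(r)=D(r_be_a-r_ae_b,r)$ span $\SSS_n'$ and vanish for $r=0$. As in \cite{BT}, they satisfy
\begin{equation}\label{dab}
\begin{aligned}
{}[d_{ab}(r),d_{pq}(s)]={}&r_bs_p\,d_{aq}(r+s)-r_bs_q\,d_{ap}(r+s)\\
&-r_as_p\,d_{bq}(r+s)+r_as_q\,d_{bp}(r+s).
\end{aligned}
\end{equation}

Let $\Omega^k$ be the space of differential $k$-forms with coefficients in $A_n$. We recall the following result from \cite{T} and \cite[Theorem 4.16]{DGYZ}.

\begin{lemma}\label{forms}
For $1\le k\le n$, the space $d\Omega^{k-1}$ of exact $k$-forms is a simple $\SSS_n$-module.
\end{lemma}

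Contraction with the invariant volume form identifies $\SSS_n'$ with $d\Omega^{n-2}$. Hence $\SSS_n'$ is \emph{graded simple}: it is nonabelian and has no nonzero proper graded ideal.

For a $2$-cocycle $\omega$ on $\SSS_n$, let $\SSS_n^\omega=\SSS_n\oplus\C z$ be the corresponding central extension. By Cartan's homotopy formula for elements of $\fh$, the components of $\omega$ of nonzero degree are coboundaries. So we may and do assume that
$$\omega\big(D(u,r),D(v,s)\big)=\delta_{r+s,0}\,\omega_r(u,v)$$
for bilinear forms $\omega_r$ on $r^\perp$. We say that $\omega$ has \emph{nonzero level} if $\omega_r\ne0$ for some $r\neq0$. Since $D(u,r)$ and $D(v,-r)$ commute in $\SSS_n$, this holds if and only if the restriction of $\omega$ to $\SSS_n'$ is not a coboundary.

The cocycles in the next lemma are the familiar ones of Roger and Lichnerowicz, see \cite{R}. We include a proof that there are no others.

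\begin{lemma}\label{cocycles}
If $n=2$, then $\lambda(r)=\omega(d_{12}(r),d_{12}(-r))$ is a linear function of $r$. If $n\ge3$, there is a skew-symmetric form $\eta$ on $\C^n$ whose restriction to $r^\perp$ is $\omega_r$ for every $r\ne0$. In both cases $\omega(d_{ab}(r),d_{pq}(-r))$ is a polynomial in $r$.
\end{lemma}

\begin{proof}
Call a subset of $\Z^n\setminus\{0\}$ closed if it is stable under $r\mapsto-r$ and under sums of two linearly independent vectors. A closed set containing $e_1,\dots,e_n$ is all of $\Z^n\setminus\{0\}$. This follows by induction on $\sum|r_i|$, using $me_1=((m-1)e_1+e_2)+(e_1-e_2)$ for the multiples of a basis vector.

Let $n=2$. Then $\lambda$ is odd, and the cocycle identity gives $\lambda(r+s)=\lambda(r)+\lambda(s)$ for independent $r,s$. So the set on which $\lambda(r)=r_1\lambda(e_1)+r_2\lambda(e_2)$ is closed, and $\lambda$ is linear.

Let $n\ge3$. Take independent $r,s$, and put $m=-r-s$ and $\Pi=r^\perp\cap s^\perp$. For $u\in r^\perp$, $v\in s^\perp$ and $w\in\Pi$, the cocycle identity reads
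\begin{equation}\label{coc}
\omega_m\big(w,(u|s)v-(v|r)u\big)=(v|r)\,\omega_r(u,w)-(u|s)\,\omega_s(v,w).
\end{equation}
With $v\in\Pi$ and $(u|s)=1$ we get $\omega_m(w,v)=-\omega_s(v,w)$. The same holds for each pair among $r,s,m$. Hence $\omega_r,\omega_s,\omega_m$ agree on $\Pi$ and are skew-symmetric there. Every rational $v\in m^\perp$ is orthogonal to some $s\in\Z^n$ independent of $m$. Thus $\omega_m$ is skew-symmetric on $m^\perp$, and consequently $\omega_{-m}=\omega_m$.

Define $\eta(e_i,e_j)=\omega_{e_l}(e_i,e_j)$ for any $l\ne i,j$; this does not depend on $l$. One checks directly that $\delta_{r+s,0}\,\eta(u,v)$ is a cocycle. After subtracting it, we have $\omega_{e_l}=0$ for all $l$. Suppose that $\omega_r=\omega_s=0$ with $r,s$ independent, and choose $u,v$ with $(u|s)=(v|r)=1$. Then $m^\perp=\Pi\oplus\C(v-u)$. The form $\omega_m$ vanishes on $\Pi\times\Pi$, and $\omega_m(\Pi,v-u)=0$ by \eqref{coc}. So $\omega_m=0$. Thus $\{r\neq0\mid\omega_r=0\}$ is closed, and the lemma follows.
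\end{proof}

\subsection{Systems of fields}
We use formal series in $\fg[[t^{\pm1}]]$, and similar series in several variables. Products and brackets of series in different variables are taken coefficientwise. The Weyl algebra $\K_1=\C[t^{\pm1},d/dt]$ acts on $\fg[[t^{\pm1}]]$ and commutes with $\ad\fg$. Put $\cZ=\C[t^{\pm1}]z$.

\begin{definition}\label{system}
A \emph{system of fields} in $\fg$ is a subspace $\cR\subseteq\fg[[t^{\pm1}]]$ with the following properties.
\begin{itemize}
\item[(F1)] $\cR$ contains $\cZ$ and is stable under $\K_1$ and $\ad\fg$.
\item[(F2)] For all $a,b\in\cR$ there is a product $p(t_1,t_2)$ of factors $t_1-\alpha t_2$, with $\alpha\in\C\setminus\{0\}$, such that $p(t_1,t_2)[a(t_1),b(t_2)]=0$.
\end{itemize}
The coefficients of the elements of $\cR$ span an ideal $\fl$ of $\fg$, and $\cR$ is a module over $\cA=U(\fl)\ot\K_1$. We call $\cR$ \emph{nondegenerate} if every nonzero $\cA$-submodule of $\cR$ has nonzero intersection with $\cZ$.
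\end{definition}

For finitely many fields, one polynomial $p$ serves in (F2) for all pairs in their linear span.

\begin{lemma}\label{essential}
Let $\cR$ be nondegenerate and let $E$ be a vector space. Every nonzero $\cA^{\ot k}$-submodule $\cN$ of $\cR^{\ot k}\ot E$ has nonzero intersection with $\cZ^{\ot k}\ot E$.
\end{lemma}

\begin{proof}
Let $k=1$. Choose $0\neq v=\sum a_i\ot\epsilon_i\in\cN$, with the $\epsilon_i$ linearly independent, such that as few $a_i$ as possible lie outside $\cZ$. If $a_1\notin\cZ$, there is $T\in\cA$ with $0\ne Ta_1\in\cZ$. Since $T\cZ\subseteq\cZ$, the element $Tv\neq0$ contradicts the choice of $v$. So $v\in\cZ\ot E$. For general $k$, apply this to each tensor factor in turn, absorbing the other factors into $E$.
\end{proof}

\section{Ideals of $\cU(\fg)$}

In this section $\cR$ is a system of fields in $\fg$, and $\fc$ is the centralizer of $\fl$ in $\fg$. It is an ideal containing $z$. We fix a complement $\fm$ of $\fc$ as in \eqref{pbw}. All statements and proofs hold equally for $\cP$ in place of $\cU$.

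Fix an $\ad\fl$-stable subspace $I\subseteq\cU(\fg)$, a subspace $E\subseteq\cU(\fc)$ and an integer $k\geq1$. Define
$$\begin{gathered}
\mu:\cR^{\ot k}\ot E\longrightarrow\cU(\fg)[[t_1^{\pm1},\dots,t_k^{\pm1}]],\\
a_1\ot\cdots\ot a_k\ot\epsilon\longmapsto a_1(t_1)\cdots a_k(t_k)\,\epsilon .
\end{gathered}$$
Let $\cN$ be the set of all $v\in\cR^{\ot k}\ot E$ for which there is a nonzero $P\in\C[t_1,\dots,t_k]$ such that all coefficients of $P\mu(v)$ lie in $I$. It is a subspace.

Although $I$ is only stable under the diagonal action of $\fl$, the space $\cN$ is stable under the action on each factor separately.

\begin{lemma}\label{separate}
$\cN$ is an $\cA^{\ot k}$-submodule of $\cR^{\ot k}\ot E$.
\end{lemma}

\begin{proof}
Let $v\in\cN$ and let $P$ be as above. The map $\mu$ commutes with $t_i^{\pm1}$ and with $\partial_i=\partial/\partial t_i$, and
$$P^2\partial_i\mu(v)=P\,\partial_i\big(P\mu(v)\big)-(\partial_iP)\,P\mu(v).$$
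So $\cN$ is stable under $\K_1^{\ot k}$.

Now take $b\in\cR$ and a new variable $t_0$. Let $G_j$ be the series in $t_0,\dots,t_k$ obtained by letting $\ad b(t_0)$ act on the $j$-th tensor factor of $v$ and then applying $\mu$. Since $\fl$ commutes with $E$, we have
$$\ad b(t_0)\,\mu(v)=G_1+\cdots+G_k .$$
By (F2) there is a polynomial $p$ with $p(t_0,t_j)G_j=0$ for all $j$.

The polynomials $p(t_0,t_1),\dots,p(t_0,t_k)$ are pairwise coprime in the ring $\C(t_1,\dots,t_k)[t_0]$. Fix $i$. By the Chinese remainder theorem, after clearing denominators, there are $Q\in\C[t_0,\dots,t_k]$ and $0\ne P'\in\C[t_1,\dots,t_k]$ such that
$$Q\equiv P'\bmod p(t_0,t_i),\qquad Q\equiv0\bmod p(t_0,t_j)\quad(j\ne i)$$
in $\C[t_0,\dots,t_k]$. Therefore
$$PP'G_i=Q\,\ad b(t_0)\big(P\mu(v)\big),$$
and the right side has all its coefficients in $I$. The polynomial $PP'$ does not involve $t_0$. Extracting the coefficient of a power of $t_0$, we see that any coefficient of $b$, acting on the $i$-th factor, maps $v$ into $\cN$. These coefficients span $\fl$.
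\end{proof}

For $b\in\cR$ define a linear map $\beta_b:\fm\to\cR$ by $\beta_b(X)=[b(t),X]$. Its values lie in $\cR$ by (F1).

\begin{lemma}\label{pigeon}
Let $y\in I$ be the image under \eqref{pbw} of $\xi_0+\dots+\xi_k$, where $\xi_j\in\Sigma^j\ot E$. Then
$$(\beta_{b_1}\ot\cdots\ot\beta_{b_k}\ot1)\,\xi_k\in\cN\qquad\text{for all }b_1,\dots,b_k\in\cR .$$
\end{lemma}

\begin{proof}
Choose a finite-dimensional subspace $\fm_0\subseteq\fm$ with $\xi_j\in\fm_0^{\ot j}\ot E$ for all $j$. Choose $p$ that serves in (F2) for all pairs of fields in the span of the $b_i$ and the spaces $\beta_{b_i}(\fm_0)$. Put
$$P=\prod_{1\le i<i'\le k}p(t_i,t_{i'}),\qquad T=\ad b_1(t_1)\cdots\ad b_k(t_k).$$

Consider a product $X_1\cdots X_j\epsilon$ with $X_l\in\fm_0$, $\epsilon\in E$ and $j\le k$. By the Leibniz rule, $T(X_1\cdots X_j\epsilon)$ is a sum over all maps $\phi:\{1,\dots,k\}\to\{1,\dots,j\}$. In the term of $\phi$, the factor $X_l$ is acted on by the operators $\ad b_i(t_i)$ with $\phi(i)=l$.

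Suppose that some fibre $\phi^{-1}(l)$ has at least two elements, and let $i<i'$ be the two largest. The two innermost brackets on $X_l$ form the series
$$\big[b_i(t_i),\ \beta_{b_{i'}}(X_l)(t_{i'})\big],$$
which is killed by $p(t_i,t_{i'})$. So $P$ kills the term of $\phi$.

Only injective maps $\phi$ remain. If $j<k$ there are none, and $PT(X_1\cdots X_j\epsilon)=0$. If $j=k$, the term of a permutation $\phi$ is the product of the series $\beta_{b_i}(X_{\phi(i)})(t_i)$, in some order, times $\epsilon$. After multiplication by $P$ these series can be reordered freely, again by (F2). Since $\xi_k$ is symmetric, we obtain
$$P\,T(y)=k!\;P\,\mu\big((\beta_{b_1}\ot\cdots\ot\beta_{b_k}\ot1)\,\xi_k\big).$$
All coefficients of the left side lie in $I$.
\end{proof}

We can now prove the main theorem.

\begin{theorem}\label{main}
Let $\cR$ be a nondegenerate system of fields in $\fg$.
\begin{itemize}
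\item[(a)] The map $I\mapsto I\cap\cU(\fc)$ is a bijection from the ideals of $\cU(\fg)$ onto the $\ad\fg$-stable ideals of $\cU(\fc)$. Its inverse is $I_0\mapsto\cU(\fg)I_0$.
\item[(b)] If $\fc=\C z$, then every nonzero $\ad\fl$-stable subspace of $\cU(\fg)$ contains $1$. In particular, $\cU(\fg)$ is simple with center $\C$.
\end{itemize}
The same statements hold for $\cP(\fg)$ and its Poisson ideals.
\end{theorem}

\begin{proof}
Let $I$ be an $\ad\fl$-stable subspace of $\cU(\fg)$, and let $E$ be a subspace of $\cU(\fc)$. Denote by $\cU_E$ the image of $\bigoplus_k\Sigma^k\ot E$ under \eqref{pbw}.

\smallskip
\noindent{\bf Claim.} If $I\cap\cU_E\neq0$, then $I\cap E\ne0$.
\smallskip

Write a nonzero element of $I\cap\cU_E$ as the image of $\xi_0+\dots+\xi_k$ with $\xi_k\ne0$. We may assume $k\ge1$. Since $\fm\cap\fc=0$, the maps $\beta_b$ for $b\in\cR$ have no common kernel. Choosing $b_1,\dots,b_k$ one at a time, we can arrange that $(\beta_{b_1}\ot\cdots\ot\beta_{b_k}\ot1)\xi_k\ne0$. Thus $\cN\ne0$ by Lemma \ref{pigeon}.

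By Lemmas \ref{separate} and \ref{essential}, $\cN$ contains a nonzero $v\in\cZ^{\ot k}\ot E$. As $z=1$ in $\cU(\fg)$, the series $\mu(v)$ is a nonzero Laurent polynomial with coefficients in $E$. So is $P\mu(v)$ for every $P\ne0$. For a suitable $P$ its coefficients also lie in $I$. This proves the claim.

\smallskip
Part (b) is the claim with $E=\C$. For (a), let $I_0$ be an $\ad\fg$-stable ideal of $\cU(\fc)$. Then $\cU(\fg)I_0=\cU_{I_0}$ is an ideal, and by \eqref{pbw} it meets $\cU(\fc)$ in $I_0$. Conversely, let $I$ be an ideal, put $I_0=I\cap\cU(\fc)$, and let $E$ be a complement of $I_0$ in $\cU(\fc)$. Then $\cU(\fg)=\cU_{I_0}\oplus\cU_E$ and $\cU_{I_0}\subseteq I$. Since $I\cap E=0$, the claim gives $I\cap\cU_E=0$. Hence $I=\cU_{I_0}$.
\end{proof}

\begin{remark}
Nondegeneracy cannot be replaced by the condition that every nonzero ideal of $\fg$ contains $z$. Let $\fg=\C[x^{\pm1},y]$ with bracket $\{f,g\}=f_yg_x-f_xg_y$, and let $z=1$. Every nonzero ideal contains $z$, and $\fg$ is spanned by the coefficients of the mutually local fields $\sum_jx^jy^lt^{-j}$. But $f\mapsto\{f,\cdot\,\}+f-yf_y$ defines a homomorphism $\cU(\fg)\to\K_2$. It is not injective, by Gelfand--Kirillov dimension.
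\end{remark}

\section{The algebras $\cU(\SSS_n^\omega)$}

We use a variant of the exp-polynomial Lie algebras of Billig and Zhao \cite{BZ}. A function on a lattice is \emph{exp-polynomial} if it is a finite sum of products of polynomials and characters. Let $\fg$ be $\Z^n$-graded, with $z\in\fg_0$. We call $\fg$ \emph{exp-polynomial} if $\fg=\fl+\mathfrak d$, where the following conditions hold.
\begin{itemize}
\item The space $\fl$ is spanned by $z$ and finitely many families $g_\alpha(r)\in\fg_r$, $r\in\Z^n$, not necessarily linearly independent, such that
\begin{equation}\label{exp}
[g_\alpha(r),g_\beta(s)]=\sum_\nu f_{\alpha\beta}^\nu(r,s)\,g_\nu(r+s)+\delta_{r+s,0}\,f_{\alpha\beta}(r)\,z
\end{equation}
for exp-polynomial functions $f_{\alpha\beta}^\nu$ and $f_{\alpha\beta}$.
\item Each element of $\mathfrak d\subseteq\fg_0$ acts on $\fl_r$ by a scalar that is linear in $r$.
\end{itemize}

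Fix $0\ne\gamma\in\Z^n$. Let $\cR_\gamma$ be the span of $\cZ$ and all series
\begin{equation}\label{fields}
\sum_{j\in\Z}f(j)\,g_\alpha(r+j\gamma)\,t^{-j},\qquad r\in\Z^n,\quad f\text{ exp-polynomial}.
\end{equation}
A series $a=\sum_ja_jt^{-j}$ is said to have degree $r$ if $a_j\in\fg_{r+j\gamma}$ for all $j$.

\begin{lemma}\label{graded}
$\cR_\gamma$ is a system of fields whose coefficients span $\fl$, and it is a graded $\cA$-module. It is nondegenerate provided that every nonzero graded submodule has nonzero intersection with $\cZ$.
\end{lemma}

\begin{proof}
Property (F1) follows from \eqref{exp} and the condition on $\mathfrak d$. Let $a,b$ be of the form \eqref{fields} and put $\phi_j(i)=[a_i,b_{j-i}]$. By \eqref{exp}, there is a finite set of functions $i\mapsto i^l\alpha^i$, independent of $j$, such that each $\phi_j$ is a combination of them with coefficients in $\fg$. Multiplying $[a(t_1),b(t_2)]$ by $t_1-\alpha t_2$ replaces $\phi_j(i)$ by $\phi_{j+1}(i+1)-\alpha\phi_{j+1}(i)$. A product of such factors kills all the $\phi_j$, which proves (F2).

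The algebra $\cA$ is graded by $\deg t=\gamma$ and $\deg(d/dt)=-\gamma$, and $\cR_\gamma$ is a graded module. Under the hypothesis, for every homogeneous $a\ne0$ there is a homogeneous $T\in\cA$ with $0\ne Ta\in\cZ$. Now argue as in Lemma \ref{essential}, counting the homogeneous components of an element that lie outside $\cZ$.
\end{proof}

For a graded submodule $\cJ\subseteq\cR_\gamma$, let $\fj_r$ be the space of coefficients $a_0$ of the elements $a\in\cJ$ of degree $r$. Then $\fj=\bigoplus_r\fj_r$ is a graded ideal of $\fl$. Since $\cJ$ is stable under $t^{\pm1}$, the ideal $\fj$ contains all coefficients of all elements of $\cJ$. A homogeneous series with coefficients in $\C z$ has at most one nonzero term. Hence $\fj\subseteq\C z$ implies $\cJ\subseteq\cZ$.

\begin{proposition}\label{heis}
Let $\fg$ be exp-polynomial, with $\fl/\C z$ graded simple. Suppose that $\mathfrak H=\bigoplus_{j\in\Z}\fl_{j\gamma}$ satisfies $[\mathfrak H,\mathfrak H]=\C z$. Then $\cR_\gamma$ is nondegenerate.
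\end{proposition}

\begin{proof}
Let $\cJ$ be a graded submodule not contained in $\cZ$. Then $\fj+\C z=\fl$. So there are homogeneous $X\in\mathfrak H$ and $Y\in\mathfrak H\cap\fj$ with $[X,Y]\ne0$. Choose $a\in\cJ$, of degree in $\Z\gamma$, with $a_0=Y$. All coefficients of $a$ lie in $\mathfrak H$. Hence $[X,a]\in\cJ$ is a nonzero homogeneous series with coefficients in $\C z$, and it belongs to $\cZ$. Now apply Lemma \ref{graded}.
\end{proof}

The following theorem is the main result of this section.

\begin{theorem}\label{Sn}
Let $n\ge2$ and let $\omega$ be a $2$-cocycle on $\SSS_n$. Let $\fg$ be $\SSS_n^\omega$ or its subalgebra $\SSS_n'\oplus\C z$. The following are equivalent:
\begin{itemize}
\item[(a)] the restriction of $\omega$ to $\SSS_n'$ is not a coboundary;
\item[(b)] $\cU(\fg)$ is simple;
\item[(c)] $\cP(\fg)$ is Poisson simple.
\end{itemize}
\end{theorem}

\begin{proof}
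If (a) fails, then $\SSS_n'$ is an ideal of $\fg$ not containing $z$. So (b) and (c) fail by Lemma \ref{obvious}.

Assume (a), and choose $\gamma\neq0$ with $\omega_\gamma\ne0$. By \eqref{dab} and Lemma \ref{cocycles}, $\fg$ is exp-polynomial, with $\fl=\SSS_n'\oplus\C z$ and $\mathfrak d=\fh$ or $0$. For $u,v\in\gamma^\perp$ the vector fields $D(u,i\gamma)$ and $D(v,j\gamma)$ commute in $\SSS_n$. Thus $[\mathfrak H,\mathfrak H]=\C z$. Since $\SSS_n'$ is graded simple, $\cR_\gamma$ is nondegenerate by Proposition \ref{heis}.

The centralizer $\fc$ of $\fl$ is graded. It has no component of nonzero degree, because $\SSS_n'$ is graded simple. As $\fh$ acts faithfully on $\fl$, we get $\fc=\C z$. Theorem \ref{main} gives (b) and (c).
\end{proof}

We next treat two families that extend the case $n=2$. Let $f(r,s)$ be either a skew-symmetric $\C$-valued bilinear form on $\Z^n$, or $\sigma(r,s)-\sigma(s,r)$ for a bicharacter $\sigma$ with $\sigma(r,r)=1$. Assume that $f(r,\cdot\,)\neq0$ for every $r\ne0$. For an additive map $\lambda:\Z^n\to\C$, let $\mathfrak L(f,\lambda)$ be the Lie algebra with basis $z$ and $L_r$, $r\ne0$, in which $z$ is central and
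$$[L_r,L_s]=f(r,s)L_{r+s}+\delta_{r+s,0}\,\lambda(r)z\qquad(L_0=0).$$
The first choice of $f$ gives central extensions of Hamiltonian vector fields on a torus. The second gives those of the Lie algebra of a simple quantum torus.

\begin{proposition}\label{ham}
The algebra $\cU(\mathfrak L(f,\lambda))$ is simple if and only if $\lambda\ne0$.
\end{proposition}

\begin{proof}
For $\lambda=0$ use Lemma \ref{obvious}. Let $\lambda(\gamma)\ne0$. The Lie algebra $\fl=\mathfrak L(f,\lambda)$ is exp-polynomial and $[\mathfrak H,\mathfrak H]=\C z$. Given $r,s\ne0$, choose $m$ outside the two proper subgroups defined by $f(r,m)=0$ and by $f(m,s)=0$. Then $[[L_r,L_{m-r}],L_{s-m}]=f(r,m)f(m,s)L_s\neq0$. So $\fl/\C z$ is graded simple and $\fc=\C z$. Apply Proposition \ref{heis} and Theorem \ref{main}.
\end{proof}

Finally, let $\dot\fg$ be a finite-dimensional simple Lie algebra with Killing form $(\,,\,)$, and let $\kappa\in\C$. Let $\fk=\Omega^1/dA_n$, and let $K(v,r)$ be the class of $x^r\sum_iv_i\,dx_i/x_i$, so that $K(r,r)=0$. The toroidal extended affine Lie algebra \cite{Bi} is $\tau=(\dot\fg\ot A_n)\oplus\fk\oplus\SSS_n$. Here $\fk$ commutes with $(\dot\fg\ot A_n)\oplus\fk$, and
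\begin{align*}
[y\ot x^r,y'\ot x^s]&=[y,y']\ot x^{r+s}+(y,y')K(r,r+s),\\
[D(u,r),y\ot x^s]&=(u|s)\,y\ot x^{r+s},\\
[D(u,r),K(v,s)]&=(u|s)K(v,r+s)+(u|v)K(r,r+s).
\end{align*}
The bracket of $D(u,r)$ and $D(v,s)$ has the additional term $\kappa(u|s)(v|r)K(r,r+s)$. The component $\fk_0$ is central. For $0\neq\chi\in\fk_0^*$ put $\tau_\chi=\tau/\ker\chi$, and let $z$ be the element of $\fk_0/\ker\chi$ with $\chi(z)=1$.

\begin{proposition}\label{eala}
For $n\ge2$ and $\chi\ne0$, the algebra $\cU(\tau_\chi)$ is simple.
\end{proposition}

\begin{proof}
We keep the same letters for the images in $\tau_\chi$. This Lie algebra is exp-polynomial, with $\fl=(\dot\fg\ot A_n)\oplus\fk\oplus\SSS_n'$ and $\mathfrak d=\fh$. We use two facts. First, every homogeneous element outside $\fk$ has a bracket with some $y\ot x^s$ that again lies outside $\fk$. Second, $\fk/\C z\cong d\Omega^1$ is an infinite-dimensional simple $\SSS_n$-module, by Lemma \ref{forms}. Together they show that $\fc=\C z$.

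Choose $\gamma\in\Z^n$ with $K(\gamma,0)\ne0$ in $\tau_\chi$. Note that $K(\gamma,j\gamma)=0$ for $j\ne0$. By Lemma \ref{graded} and Theorem \ref{main}, it suffices to show that a graded submodule $\cJ\not\subseteq\cZ$ of $\cR_\gamma$ contains a nonzero element of $\cZ$.

{\it Case (i): $\fj\subseteq\fk$.} By the second fact, $\fj_\gamma=\fk_\gamma$. Take $a\in\cJ$ of degree $\gamma$ with $a_0=K(v,\gamma)$ and $v\notin\C\gamma$. Take $u\in\gamma^\perp$ with $(u|v)=1$. Then $[D(u,-\gamma),a]=-K(\gamma,0)$.

{\it Case (ii): $\fj\not\subseteq\fk$.} Replace $\cJ$ by its submodule of series with coefficients in $(\dot\fg\ot A_n)\oplus\fk$. By the first fact, we still have $\fj\not\subseteq\fk$. Since $\dot\fg\ot A_n$ is graded simple, $\fj$ maps onto it. Let $\dot\fh$ be a Cartan subalgebra of $\dot\fg$, and take $h\in\dot\fh$ with $(h,h)=1$. There is $a\in\cJ$ of degree $\gamma$ with $a_0\in h\ot x^\gamma+\fk$. Passing to the component of weight zero for $\dot\fh\ot1$, we may assume that all coefficients of $a$ lie in $(\dot\fh\ot A_n)\oplus\fk$. Then $[h\ot x^{-\gamma},a]=-K(\gamma,0)$.
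\end{proof}

\section{Lie conformal algebras and the Virasoro algebra}

We first recall some facts from \cite[Chapter 2]{K}. Let $R$ be a Lie conformal algebra with derivation $\partial$ and products $a_{(j)}b$, $j\geq0$. Its Lie algebra of modes is
$$\Lie R=R[t^{\pm1}]/(\partial+d/dt)R[t^{\pm1}].$$
Let $a_{[m]}$ be the class of $at^m$, and put $a(t)=\sum_ma_{[m]}t^{-m-1}$. The map $a\mapsto a_{[-1]}$ is injective, and $(\partial a)(t)=a'(t)$. The series $[a(t_1),b(t_2)]$ is killed by a power of $t_1-t_2$, and
\begin{align}
[a_{[m]},b(t)]&=\sum_{j\ge0}\binom mjt^{m-j}(a_{(j)}b)(t),\label{comm}\\
(a_{(j)}b)(t)&=\sum_{i=0}^j\binom ji(-t)^{j-i}[a_{[i]},b(t)].\label{prod}
\end{align}
If $0\ne\one\in R$ and $\partial\one=0$, then $\one(t)$ is the constant series $z=\one_{[-1]}\neq0$.

\begin{theorem}\label{conf}
Let $R$ be a Lie conformal algebra of any rank with center $\C\one\ne0$, where $\partial\one=0$. Let $\fg=\Lie R$, let $\fc$ be the center of $\fg$, and let $z=\one_{[-1]}$. The following are equivalent:
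\begin{itemize}
\item[(a)] every nonzero ideal of $R$ contains $\one$;
\item[(b)] every ideal of $\cU(\fg)$ is generated by its intersection with $\cU(\fc)$;
\item[(c)] $\cU(\fg/\ker\chi)$ is simple for every $\chi\in\fc^*$ with $\chi(z)=1$.
\end{itemize}
They are also equivalent to the Poisson analogues of {\rm(b)} and {\rm(c)}.
\end{theorem}

\begin{proof}
(a)$\Rightarrow$(b). Let $\cR$ be the image of the map $\C[t^{\pm1}]\ot R\to\fg[[t^{\pm1}]]$ given by $f\ot a\mapsto f(t)a(t)$. By \eqref{comm}, it is a system of fields with $\fl=\fg$. By Theorem \ref{main}, it suffices to prove that every nonzero submodule $\cJ$ of $\cR$ contains $z$.

Let $M$ be the preimage of $\cJ$ in $\C[t]\ot R$. It is nonzero. It is stable under $\nabla=d/dt\ot1+1\ot\partial$, and under the operators $1\ot a_{(j)}$ by \eqref{prod}. Let $l$ be the least degree in $t$ of a nonzero element of $M$. The coefficients of $t^l$ in the elements of $M$ of degree at most $l$ form a nonzero ideal of $R$. By (a), $M$ contains an element
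$$v=t^l\ot\one+t^{l-1}\ot b+\cdots.$$
Suppose that $l>0$. The elements $(1\ot a_{(j)})v$ and $\nabla v$ have degree less than $l$, so they vanish. The first condition says that $b$ is central, whence $\partial b=0$. The second gives $l\one+\partial b=0$, a contradiction. So $l=0$ and $z\in\cJ$.

(b)$\Rightarrow$(c). The algebra $\cU(\fg/\ker\chi)$ is the quotient of $\cU(\fg)$ by the ideal generated by a maximal ideal of $\cU(\fc)$. By (b), this ideal is maximal.

(c)$\Rightarrow$(a). Let $J$ be a nonzero ideal of $R$ with $\one\notin J$, and let $\fa$ be the kernel of $\fg\to\Lie(R/J)$. Then $z\notin\fa$. Since $J$ is not central in $R$, formula \eqref{prod} shows that $\fa\not\subseteq\fc$. Choose $\chi$ with $\chi(z)=1$ and $\chi(\fa\cap\fc)=0$. The image of $\fa$ in $\fg/\ker\chi$ is a nonzero ideal not containing $z$. By Lemma \ref{obvious}, (c) fails.

The same three arguments apply to $\cP$.
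\end{proof}

The hypotheses and condition (a) hold for every non-split central extension of a simple Lie conformal algebra by $\C\one$. Indeed, a nonzero ideal not containing $\one$ would be a splitting. This covers $W_{1+\infty}$, and it recovers the theorem of \cite{BS} for the derived algebras of untwisted affine Lie algebras.

The Virasoro algebra $\Vir$ is $\Lie R$ for $R=\C[\partial]L\oplus\C C$, where $\partial C=0$ and the nonzero products of $L$ with itself are
$$L_{(0)}L=\partial L,\qquad L_{(1)}L=2L,\qquad L_{(3)}L=C/2.$$
We also write $C$ for $C_{[-1]}$, which spans the center of $\Vir$.

\begin{theorem}\label{vir}
The algebra $U(\Vir)/(C-c)$ is simple for every $c\ne0$. The primitive ideals of $U(\Vir)$ not containing $C$ are exactly the ideals $(C-c)$ with $c\ne0$.
\end{theorem}

\begin{proof}
By induction on $j$, the element $L_{(j+3)}\partial^jL$ is a nonzero multiple of $C$, and $L_{(m)}\partial^jL=0$ for $m>j+3$. So the center of $R$ is $\C C$, and every nonzero ideal of $R$ contains $C$. Apply Theorem \ref{conf} with $\one=C/c$. For the second statement, $U(\Vir)$ has countable dimension, so $C$ acts by a scalar on every simple module.
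\end{proof}

Let $W=\Vir/\C C$ be the Witt algebra, and take $z=C$. Let $F_k\subseteq\cP(\Vir)$ be the span of the products of at most $k$ elements of $\Vir$, with $F_{-1}=0$. For $k\geq1$, the Virasoro cocycle gives the extension of $W$-modules
\begin{equation}\label{ext}
0\longrightarrow S^{k-1}(W)\longrightarrow F_k/F_{k-2}\longrightarrow S^k(W)\longrightarrow0 .
\end{equation}
Etingof's conjecture, as stated in \cite{FKK}, is that \eqref{ext} does not split over the submodules $\Delta^{2d}S^k(W)$, where $\Delta$ is the Vandermonde determinant.

\begin{proposition}\label{etingof}
The extension \eqref{ext} does not split over any nonzero submodule of $S^k(W)$.
\end{proposition}

\begin{proof}
Suppose that it does. Then there is a submodule $I\subseteq F_k$ with $I\cap F_{k-1}=F_{k-2}$ and $I\not\subseteq F_{k-1}$. We use Section 3 for $\cP(\Vir)$, with $E=\C$ and with $\cR$ as in the proof of Theorem \ref{conf}. Let $\fm$ be the span of the $L_{[m]}$, identified with $\C[t^{\pm1}]$ by $L_{[m]}\mapsto t^m$. For $g\in\fm$, formula \eqref{comm} gives
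$$\beta_L(g)=-g(t)L'(t)-2g'(t)L(t)-\tfrac1{12}g'''(t)C.$$
By \eqref{prod}, $L_{(4)}$ acts on $\cR$ as a $\C[t^{\pm1}]$-linear element of $\cA$, and $L_{(4)}\beta_L(g)=-2g(t)C$.

Take $y\in I\setminus F_{k-1}$, and regard its leading tensor $\xi\in\Sigma^k$ as a nonzero Laurent polynomial in $t_1,\dots,t_k$. By Lemmas \ref{separate} and \ref{pigeon},
$$v=(L_{(4)}\beta_L\ot\beta_L\ot\cdots\ot\beta_L)\,\xi\in\cN.$$
The coefficients of $\mu(v)$ lie in $F_{k-1}$. So for some $P\ne0$ the coefficients of $P\mu(v)$ lie in $I\cap F_{k-1}=F_{k-2}$. Passing to $S^{k-1}(W)$, we get an identity
$$\sum_{j_2,\dots,j_k\in\{0,1\}}f_{j_2\dots j_k}\,L^{(j_2)}(t_2)\cdots L^{(j_k)}(t_k)=0,$$
where the $f_{j_2\dots j_k}$ are Laurent polynomials in $t_1,\dots,t_k$ and $f_{1\dots1}=\pm2P\xi\neq0$.

For each Laurent polynomial $\varphi$, some linear form on $W$ takes $L(t)$ to $\varphi(t)$. So the identity holds with $\varphi$ in place of $L$. Evaluate it at a point $(\alpha_1,\dots,\alpha_k)$ with distinct nonzero coordinates at which $f_{1\dots1}\ne0$. Choosing $\varphi$ with $\varphi(\alpha_i)=0$ and $\varphi'(\alpha_i)=1$ for all $i$ gives a contradiction.
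\end{proof}

We collect the consequences for modules in one statement.

\begin{theorem}\label{summary}
Let $\fg$ be one of the following Lie algebras:
\begin{itemize}
\item[(a)] $\SSS_n^\omega$ or $\SSS_n'\oplus\C z$, where $n\ge2$ and $\omega$ has nonzero level;
\item[(b)] $\Vir$, with $z=C/c$ and $c\ne0$;
\item[(c)] $\mathfrak L(f,\lambda)$ with $\lambda\ne0$;
\item[(d)] $\tau_\chi$ with $n\geq2$ and $\chi\ne0$.
\end{itemize}
Then $U(\fg)/(z-1)$ is simple. Every nonzero $\fg$-module on which $z$ acts as the identity has annihilator exactly $(z-1)$. There is no homomorphism from $U(\fg)/(z-1)$ to a nonzero algebra of finite Gelfand--Kirillov dimension.
\end{theorem}

\begin{proof}
Simplicity is Theorems \ref{Sn} and \ref{vir} and Propositions \ref{ham} and \ref{eala}. Every homomorphism from $\cU(\fg)$ to a nonzero algebra is therefore injective, and $\cU(\fg)$ has infinite Gelfand--Kirillov dimension.
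\end{proof}

In particular, \eqref{shen} has no analogue at nonzero level, even with target $\K_m\ot U(\fa)$ for arbitrary $m$ and an arbitrary finite-dimensional Lie algebra $\fa$. The results of this paper do not describe the ideals at level zero, where the modules $\mathcal F(P,V)$ live.

\end{document}
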